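\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\II}{\mathcal I}
\newcommand{\DD}{\mathcal D}
\newcommand{\FF}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\aaa}{\mathtt a}
\newcommand{\bbb}{\mathtt b}
\newcommand{\iii}{\mathtt i}
\newcommand{\jjj}{\mathtt j}
\newcommand{\uuu}{\mathtt u}
\newcommand{\vvv}{\mathtt v}
\newcommand{\fii}{\varphi}
\newcommand{\eps}{\varepsilon}
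\newcommand{\ol}{\overline}
\newcommand{\dimh}{\dim_{\mathrm H}}
\newcommand{\dimconf}{\dim_{\mathrm{conf}}}

\begin{document}

\title[Self-conformal systems without exponential separation]{Dimension of self-conformal systems without exponential separation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
K\"aenm\"aki proved the dimension drop conjecture for $\mathcal C^2$-generic conformal iterated function systems on planar Jordan domains by verifying exponential separation. We obtain the dimension formulas without exponential separation. Consider an irreducible conformal system in $\R^d$ which is not conjugate to a self-similar system with a virtually solvable rotation group. We show that each of its self-conformal measures has dimension $\min\{d,h/\chi\}$, where $h$ is the random walk entropy and $\chi$ the Lyapunov exponent. For $d\ge3$ there is no further hypothesis. For $d\le2$ it suffices that the generators be algebraic functions, for instance polynomials or M\"obius maps with arbitrary coefficients, or that distinct compositions of length $n$ be $\exp(-C^n)$ apart for infinitely many $n$. We also remove the topological hypotheses from the planar genericity theorems of K\"aenm\"aki, which answers a question of his.
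\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Dimension drop and exponential separation}

Let $\Omega\subset\R^d$ be a bounded domain and $\II=\{1,\ldots,N\}$. As in \cite{Ka}, a \emph{conformal iterated function system} is a tuple $\Phi=(\fii_i)_{i\in\II}$ of maps which are conformal on a domain $\Omega'\supset\ol\Omega$, map $\ol\Omega$ into $\Omega$, and satisfy $\|D\fii_i\|<1$ on $\ol\Omega$. Conformal maps have nonvanishing derivative, and are real-analytic if $d=1$, holomorphic if $d=2$, and M\"obius if $d\ge3$. Unless stated otherwise, the generators $\fii_i$ are assumed to be injective on $\ol\Omega$. We write $X$ for the attractor, $\mu_{\mathbf p}$ for the self-conformal measure of a positive probability vector $\mathbf p$, and $\fii_\uuu=\fii_{u_1}\circ\cdots\circ\fii_{u_n}$ for a word $\uuu=u_1\cdots u_n$. An \emph{exact overlap} is an identity $\fii_\uuu=\fii_\vvv$ between distinct words of equal length.

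Let $G_n$ be the composition of $n$ independent generators with law $\mathbf p$. The \emph{random walk entropy} and the \emph{Lyapunov exponent} are
\[
 h(\mathbf p)=\lim_{n\to\infty}\tfrac1nH(G_n)\qquad\text{and}\qquad\chi(\mathbf p)=-\sum_{i\in\II}p_i\int\log\|D\fii_i\|\,d\mu_{\mathbf p},
\]
and the \emph{conformality dimension} $\dimconf(\Phi)$ is the number $s$ for which $\sum_{\uuu\in\II^n}\sup\|D\fii_\uuu\|^s=e^{o(n)}$. Without exact overlaps we have $h(\mathbf p)=H(\mathbf p)$, and the \emph{dimension drop conjecture} then predicts that
\begin{equation}\label{eq:conj}
 \dimh(X)=\min\{d,\dimconf(\Phi)\}\qquad\text{and}\qquad\dim(\mu_{\mathbf p})=\min\Bigl\{d,\frac{H(\mathbf p)}{\chi(\mathbf p)}\Bigr\},
\end{equation}
unless the system preserves a lower-dimensional structure.

The usual route to \eqref{eq:conj} is \emph{exponential separation}: distinct words of length $n$ give maps at distance at least $c^n$, for infinitely many $n$. Under this condition the formulas were proved by Hochman \cite{H14,H15} for self-similar systems, by Hochman and Solomyak \cite{HS} for M\"obius systems on the line, by Rapaport \cite{R} for analytic systems on the line, and by Feng and Rapaport \cite{FR} in the plane. B\'ar\'any, Kolossv\'ary, and Troscheit \cite{BKT} gave a sufficient condition for exponential separation on the line. K\"aenm\"aki \cite{Ka} extended it to all dimensions, and deduced that \eqref{eq:conj} holds on an open and dense set of planar systems if $\Omega$ is a Jordan domain and $\Omega'$ is simply connected. This route cannot lead to the whole conjecture, since exponential separation may fail in the absence of exact overlaps \cite{Ba,BK}.

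\subsection{The additive method}

For self-similar systems on the line the conjecture was recently proved by OpenAI \cite{OAI} and by Kittle and Kogler \cite{KK}, who showed that
\begin{equation}\label{eq:line}
 \dim(\mu_{\mathbf p})=\min\{1,h(\mathbf p)/\chi(\mathbf p)\}
\end{equation}
for every finite system of contracting similarities of $\R$. Rapaport \cite{R2} adapted the method to diagonal self-affine sets. Kittle and Kogler report that it extends to self-similar systems in $\R^d$ whose rotations generate a virtually solvable group, and they explain why it stops there: its key step estimates the entropy of a sum of independent copies of $G_n(0)$, and this relies on commutativity. We call a conformal system \emph{elementary} if it is conformally conjugate to a self-similar system whose orthogonal parts generate a virtually solvable group. For $d\le2$ this just means conjugate to a self-similar system. The present paper is about the other systems.

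\subsection{The dimension formula}

We call $\Phi$ \emph{reducible} if there is an injective conformal map $f\colon\Omega\to\R^d$ such that either $f(X)$ lies in an affine hyperplane, or the maps $f\circ\fii_i\circ f^{-1}$ are similarities whose linear parts preserve a common subspace other than $\{0\}$ and $\R^d$. Otherwise $\Phi$ is \emph{irreducible}. On the line, irreducibility says that there is no common fixed point. For $d\ge3$, a system is irreducible and non-elementary as soon as $X$ lies in no sphere or hyperplane and the generators have no common fixed point in $\R^d\cup\{\infty\}$. Both kinds of reducibility can cause a dimension drop without exact overlaps; see \cite{H15}.

\begin{theorem}\label{thm:main}
Let $\Phi$ be an irreducible, non-elementary conformal iterated function system on $\Omega\subset\R^d$. If $d\le2$, assume that one of the following holds:
\begin{enumerate}
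\item\label{it:alg} every generator is algebraic, that is, $P_i(x,\fii_i(x))\equiv0$ for a nonzero polynomial $P_i$ with complex coefficients;
\item\label{it:des} there is $C>1$ such that, for infinitely many $n$, all $\uuu,\vvv\in\II^n$ with $\fii_\uuu\ne\fii_\vvv$ satisfy
\[
 \sup_{x\in\ol\Omega}|\fii_\uuu(x)-\fii_\vvv(x)|\ge\exp(-C^n).
\]
\end{enumerate}
Then for every positive probability vector $\mathbf p$,
\begin{equation}\label{eq:main}
 \dim(\mu_{\mathbf p})=\min\Bigl\{d,\frac{h(\mathbf p)}{\chi(\mathbf p)}\Bigr\}.
\end{equation}
If in addition $\Phi$ has no exact overlaps, then both formulas in \eqref{eq:conj} hold.
\end{theorem}

Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}. For $d\ge3$ it covers every irreducible system outside the range of the additive method, including the self-similar systems whose rotation group is not virtually solvable. For non-elementary systems with $d\le2$, alternative \eqref{it:des} replaces the exponential separation of \cite{R,FR} by a doubly exponential one. Alternative \eqref{it:alg} involves no separation and no arithmetic condition on the coefficients. Even for polynomials with algebraic coefficients, it was left open in \cite{R} whether the absence of exact overlaps implies exponential separation. Together with \eqref{eq:line}, the theorem gives the following statement.

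\begin{corollary}\label{cor:line}
Let $\Phi$ be a conformal iterated function system on the line whose generators are algebraic and have no common fixed point. Then \eqref{eq:main} holds, and so does \eqref{eq:conj} if there are no exact overlaps.
\end{corollary}

We do not obtain the full conjecture for $d\le2$. Among the irreducible non-elementary systems, it remains open for those which have a transcendental generator and whose compositions approach each other faster than every double exponential; see Question~\ref{q}.

\subsection{Genericity on arbitrary domains}

Let $d=2$. Write $\mathcal S$ for the space of all systems with given $\Omega$, $\Omega'$, and $\II$, injective or not, with the $\mathcal C^2$-distance on $\ol\Omega$. Write $\mathcal S'$ for the subspace of systems with injective generators. The next theorem was proved in \cite[Theorems~1.2 and~1.3]{Ka} for a Jordan domain $\Omega$ and a simply connected $\Omega'$.

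\begin{theorem}\label{thm:generic}
Let $\Omega\subset\C$ be any bounded domain and $\Omega'\supset\ol\Omega$ any domain.
\begin{enumerate}
\item The systems satisfying the strong exponential separation condition modulo M\"obius maps contain an open and dense subset of $\mathcal S$.
\item The systems satisfying \eqref{eq:conj} for every positive $\mathbf p$ contain an open and dense subset of $\mathcal S'$.
\end{enumerate}
\end{theorem}

The separation condition is recalled, and the theorem proved, in Section~\ref{sec:generic}. The proof answers the question on multiply connected domains at the end of \cite[Section~10]{Ka}.

\subsection{Method and organization of the paper}

Suppose that $\dim(\mu_{\mathbf p})<d$. The digits of a random point of $X$ beyond the scale $e^{-\chi n}$ carry only $o(n)$ information about $G_n$. On the other hand, we show that they reveal a fixed proportion of all the entropy that $G_n$ has at finer scales. The idea of collecting information from windows of scales at uncontrolled depths is taken from \cite{OAI,KK}.

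What replaces their sumset estimate is the following observation. If two compositions $g$ and $g'$ are extremely close, then on a small cylinder they differ by a translation. Pulled back to unit size, this translation takes many values as the cylinder varies, because the derivative cocycle of a non-elementary system is spread out. But only few translations can preserve the sceneries of $\mu_{\mathbf p}$ at most scales. Hence $g$ and $g'$ send a typical cylinder measure to two almost singular measures. Sceneries go back to Furstenberg \cite{Fu}, and were used by Hochman \cite{H12} to constrain the maps which preserve a measure class. We encode them as positive harmonic functions.

Section~\ref{sec:prelim} contains the consequences of irreducibility, and Section~\ref{sec:poisson} the general theory of sceneries. In Section~\ref{sec:scen} we apply this theory to self-conformal measures and deal with the exponential scales. Section~\ref{sec:cocycle} studies differences of compositions and the derivative cocycle. Theorems~\ref{thm:main} and~\ref{thm:generic} are proved in Sections~\ref{sec:proof} and~\ref{sec:generic}.

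\section{Conformal iterated function systems and irreducibility}\label{sec:prelim}

Until the end of Section~\ref{sec:proof}, the system $\Phi$ is irreducible and $\mathbf p$ is fixed. We abbreviate $\mu=\mu_{\mathbf p}$, $\alpha=\dim(\mu)$, and $\chi=\chi(\mathbf p)$, and we write $f\mu$ for the image of $\mu$ under $f$. Logarithms are natural. The positive constants $c$ and $C$ may depend on $\Phi$ and $\mathbf p$ and may change from line to line.

\subsection{Distortion and entropy}

Fix $x_0\in X$, and for a finite word $\uuu$ put
\[
 r_\uuu=\|D\fii_\uuu(x_0)\|,\qquad k_\uuu=\lfloor-\log r_\uuu\rfloor,\qquad\hat\fii_\uuu=(\fii_\uuu-\fii_\uuu(x_0))/r_\uuu.
\]
There is $\lambda<1$ with $C^{-|\uuu|}\le\|D\fii_\uuu\|\le\lambda^{|\uuu|}$ on $\ol\Omega$. We use bounded distortion in the following standard form: the maps $\hat\fii_\uuu$ are uniformly bi-Lipschitz on $\ol\Omega$, and their derivatives of each order are uniformly bounded near $\ol\Omega$. The first property follows by multiplying the estimates $|\fii_i(x)-\fii_i(y)|=\|D\fii_i(x)\||x-y|e^{O(|x-y|)}$ along an orbit. The second follows from Cauchy's estimates on an invariant complex neighborhood if $d\le2$, and from the fact that the poles stay away from $\ol\Omega$ if $d\ge3$; see \cite[Sections~4.3 and~7.1]{Ka}.

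Let $\LL$ be the set of limits of the maps $\hat\fii_\uuu$ as $|\uuu|\to\infty$. Its members are injective and conformal on $\Omega$. If $f\in\LL$, then $f\circ\fii_i$ belongs to $\LL$ after a translation and a rescaling of the target. Recall also that a conformal map $f$ with constant $\|Df\|$ is a similarity.

Let $\omega\in\II^\N$ have law $\mathbf p^\N$, let $\pi\colon\II^\N\to X$ be the coding map and $\sigma$ the shift, and put
\[
 \xi=\pi(\omega),\qquad\xi_n=\pi(\sigma^n\omega),\qquad G_n=\fii_{\omega|_n}.
\]
Thus $\xi=G_n(\xi_n)$, and $\xi_n$ has law $\mu$ and is independent of $\omega|_n$. Let $\DD_t(x)$ be the cube containing $x$ in the grid of mesh $e^{-t}$, and let $H_t=H(\DD_t(\xi))$. By Feng and Hu \cite[Theorem~2.8]{FH}, applied to an iterate of $\Phi$ if necessary, $\mu$ is exact-dimensional and $\alpha\chi$ equals the projection entropy. For a Bernoulli measure the latter is the mutual information $I(\omega_1;\xi)$. By the chain rule and the injectivity of the generators, we therefore have
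\begin{equation}\label{eq:FH}
 H_t=\alpha t+o(t)\qquad\text{and}\qquad I(\omega|_n;\xi)=\alpha\chi n.
\end{equation}
As $I(\omega|_n;\xi)=I(G_n;\xi)\le H(G_n)$, this gives the upper bound in \eqref{eq:main}.

\subsection{Analytic sets and invariant distributions}

\begin{lemma}\label{lem:zero}
No nonzero real-analytic function on $\Omega$ vanishes on $X$. Moreover, for every $q\in\N$ there are $C,\tau>0$ such that
\begin{equation}\label{eq:poly}
 \mu\{x:|P(x)|\le r\sup\nolimits_\Omega|P|\}\le Cr^\tau
\end{equation}
for all $r>0$ and all nonzero polynomials $P$ of degree at most $q$. In particular, $\mu(B(x,r))\le Cr^\tau$ for all $x$ and $r$.
\end{lemma}

\begin{proof}
Suppose that a nonzero analytic function $R$ vanishes on $X$. Not all of its derivatives do, so after replacing $R$ by one of them we may assume that $R|_X=0$ and $w=\nabla R(\pi(\iii))\ne0$ for some $\iii\in\II^\N$. For $\uuu=\iii|_n$ and $x\in X$ we get
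\[
 0=R(\fii_\uuu(x))-R(\fii_\uuu(x_0))=r_\uuu\bigl(\langle w,\hat\fii_\uuu(x)\rangle+o(1)\bigr).
\]
Hence $f(X)\subset w^\perp$ for some $f\in\LL$, contrary to irreducibility.

Let $\sup_\Omega|P|=1$. We have $P\circ\fii_\uuu=P_\uuu\circ\hat\fii_\uuu$, where the polynomial $P_\uuu(y)=P(\fii_\uuu(x_0)+r_\uuu y)$ has norm at least $cr_\uuu^q$. By the first part, no limit of the normalized functions $P_\uuu\circ\hat\fii_\uuu/\sup_\Omega|P_\uuu|$ vanishes on $X$. By compactness there is $k$ such that, for all $P$ and $\uuu$, some $\vvv\in\II^k$ satisfies $|P|\ge cr_\uuu^q$ on $\fii_{\uuu\vvv}(X)$. So if $|P(\xi)|<C^{-j}$, with $C$ large, then each of the first $j$ blocks of length $k$ in $\omega$ avoids a value determined by the preceding blocks. This has probability at most $(1-\min_ip_i^k)^j$, which proves \eqref{eq:poly}. The last claim follows from the case $q=1$.
\end{proof}

\begin{lemma}\label{lem:span}
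Let $W(x)$ be the span at $x$ of a family of real-analytic vector fields on $\Omega$, not all zero. If $D\fii_i(x)^{-1}W(\fii_i(x))\subseteq W(x)$ for all $x$ and $i$, then $W(x)=\R^d$ for every $x\in\Omega$.
\end{lemma}

\begin{proof}
Let $q\ge1$ be the maximum of $\dim W$. Lemma~\ref{lem:zero}, applied to a minor, shows that it is attained at a point $x_*=\pi(\iii)$ of $X$. Near $x_*$ the distribution $W$ is continuous and has dimension $q$. For $\uuu=\iii|_n$ with $n$ large, it follows that $D\fii_\uuu(x)W(x)=W(\fii_\uuu(x))$ for all $x\in\Omega$. Thus $\dim W\equiv q$, the inclusion in the hypothesis is an equality, and in the limit we find $f\in\LL$ with $Df(x)W(x)=W(x_*)$ for all $x$.

Suppose that $q<d$. The derivative of $\psi_i=f\circ\fii_i\circ f^{-1}$ preserves $W(x_*)$ at every point and, being conformal, it preserves $W(x_*)^\perp$ as well. So $\psi_i$ is locally a product of maps of these two subspaces. Its conformal factor can be computed from either map, and is therefore constant. The $\psi_i$ are thus similarities whose linear parts preserve $W(x_*)$, contrary to irreducibility.
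\end{proof}

\section{Poisson sceneries}\label{sec:poisson}

This section sets up a compact space of sceneries. We show that measures with small relative entropy have similar sceneries at most scales, and that aperiodic sceneries nearly determine the point at which they are taken.

\subsection{Sceneries and relative entropy}

Let $\HH=\R^d\times(0,\infty)$, let $P_r(x)=c_dr(r^2+|x|^2)^{-(d+1)/2}$ be the Poisson kernel, and let $U_\nu(x,r)=(P_r*\nu)(x)$ for a compactly supported probability measure $\nu$. Every positive harmonic function $F$ on $\HH$ satisfies Harnack's inequalities
\begin{equation}\label{eq:harnack}
 |\nabla\log F(x,r)|\le C/r\qquad\text{and}\qquad|\nabla^2\log F(x,r)|\le C/r^2.
\end{equation}
Hence the space $\FF$ of these functions modulo constant factors is compact under locally uniform convergence. Let $m$ be the finite measure $rP_r(x)\,dx\,dr$ on $\R^d\times[e^{-1},1]$, and put
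\[
 \rho(F,F')=\|\nabla\log(F/F')\|_{L^2(m)}.
\]
This is a metric by analyticity and is continuous by \eqref{eq:harnack}, so it induces the topology of $\FF$.

A similarity $A$ of ratio $a$ acts on $\HH$ by $(x,r)\mapsto(A(x),ar)$, and the resulting action $(F,A)\mapsto F\circ A$ on $\FF$ is continuous. We will repeatedly use that it is uniformly continuous when $A$ ranges over a compact set. The \emph{scenery} of $\nu$ at $x\in\R^d$ in the frame $B$, a linear similarity, is the element
\[
 F_\nu(x,B)\colon(z,r)\mapsto U_\nu(x+Bz,\|B\|r)
\]
of $\FF$. For an integer $t$, we call $F_\nu(x,e^{-t})$ the scenery at \emph{level} $t$.

\begin{lemma}\label{lem:KL}
Let $\nu$ and $\nu'$ be compactly supported probability measures, and let $K(t)$ be the relative entropy of $P_{e^{-t}}*\nu$ with respect to $P_{e^{-t}}*\nu'$. Then $K$ is nondecreasing and
\[
 \int\rho(F_\nu(x,e^{-t}),F_{\nu'}(x,e^{-t}))^2\,d\nu(x)\le2(K(t+2)-K(t)).
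\]
\end{lemma}

\begin{proof}
Put $U=U_\nu$, $U'=U_{\nu'}$, and $k(r)=\int U\log(U/U')\,dx$, the integral being taken at height $r$. The function $k$ is nonincreasing by the semigroup property and the data processing inequality. Since $U$ and $U'$ are harmonic, the Laplacian of $U\log(U/U')$ is $U|\nabla\log(U/U')|^2$. The integrand and its first two derivatives are $O((1+|x|)^{-d-1})$, locally uniformly in $r$, so
\[
 k''(r)=\int U|\nabla\log(U/U')|^2\,dx\ge0.
\]
With $a=e^{-t-1}$, the left-hand side in the lemma is therefore
\[
 \int_a^{ea}rk''(r)\,dr\le-ak'(a)+k(a)-k(ea).
\]
By convexity, $-ak'(a)\le2(k(a/e)-k(a))$, and the claim follows.
\end{proof}

\subsection{Change of variables}

\begin{lemma}\label{lem:change}
For $\mu$-almost every $x$,
\[
 \rho\bigl(F_{\fii_\uuu\mu}(\fii_\uuu(x)+D\fii_\uuu(x)y,\;e^{-t}D\fii_\uuu(x)),\;F_\mu(x+y,e^{-t})\bigr)\to0
\]
as $t\to\infty$, uniformly over all finite words $\uuu$ and all $|y|\le e^{-3t/4}$.
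\end{lemma}

\begin{proof}
We may replace $\fii_\uuu$ by $f=\hat\fii_\uuu$. If $f$ is further replaced by its affine approximation $\ell$ at $x$, then the two sceneries are equal. Writing $r=e^{-t}$, it thus suffices to show that $U_{f\mu}(z,r')/U_{\ell\mu}(z,r')\to1$ uniformly when $r'\asymp r$ and $|z-f(x)|=O(r^{3/4})$.

Fix a small $\delta>0$ and let $x'\in X$, so that $|f(x')-\ell(x')|\le C|x'-x|^2$. If $|x'-x|\le r^{2/3}$, this is $o(r)$. If $r^{2/3}\le|x'-x|\le\delta$, it is at most $C\delta|\ell(x')-z|$ for small $r$. In both cases
\[
 P_{r'}(z-f(x'))=(1+O(\delta))P_{r'}(z-\ell(x')).
\]
By the bi-Lipschitz property, the points with $|x'-x|>\delta$ contribute $O_\delta(r)$ to either integral. This is negligible, because almost every $x$ satisfies $\liminf_{s\to0}s^{-d}\mu(B(x,s))>0$, and hence
\[
 U_{\ell\mu}(z,r')\ge cr^{1-3(d+1)/4}\mu(B(x,r^{3/4}))\ge c(x)r^{1/4}.\qedhere
\]
\end{proof}

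\subsection{Points with prescribed sceneries}

We call $F\in\FF$ \emph{periodic} if it is fixed by a translation $x\mapsto x+w$ with $1\le|w|\le e$. The periodic sceneries form a compact set, and we call $F$ \emph{$\eta$-aperiodic} if its distance to this set is at least $\eta$.

\begin{lemma}\label{lem:count}
For every $\eta>0$ there is $\delta=\delta(\eta)\in(0,\eta)$ with the following property. Let $t$ and $L\ge1$ be integers, $0<\beta<\frac12$, and $F_s\in\FF$ for $t<s\le t+L$. Let $Y\subset\R^d$ have diameter at most $e^{-t}$, and suppose that for each $y\in Y$ all but at most $\beta L$ of the levels $s$ satisfy
\begin{equation}\label{eq:match}
 F_s\text{ is $\eta$-aperiodic}\qquad\text{and}\qquad\rho(F_\mu(y,e^{-s}),F_s)\le\delta.
\end{equation}
Then $Y$ is covered by $e^{\kappa(\beta)L}$ sets of diameter at most $e^{-t-L}$. Here $\kappa$ depends only on $d$, and $\kappa(\beta)\to0$ as $\beta\to0$.
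\end{lemma}

\begin{proof}
The sceneries of $\mu$ at $y$ and $y'$ at level $s$ differ by the translation $e^s(y'-y)$. By compactness we can therefore choose $\delta$ so that $e^s|y'-y|\notin[1,e]$ whenever both points satisfy \eqref{eq:match}.

Consider the points of $Y$ with a given set $J$ of exceptional levels. If $s\notin J$, then a set of such points of diameter at most $e^{-s+1}$ in fact has diameter at most $e^{-s}$. If $s\in J$, it splits into $C_d$ sets of diameter at most $e^{-s}$. So $C_d^{\beta L}$ sets suffice for each $J$, and the number of possible $J$ is at most $\exp(LH(\beta,1-\beta))$.
\end{proof}

\section{Sceneries of self-conformal measures}\label{sec:scen}

We first estimate the information in the fine digits of $\xi$. We then show that the sceneries of $\mu$ are aperiodic when $\alpha<d$, and deduce a bound for the entropy of $G_n$ at exponential scales. No separation is assumed in this section.

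\subsection{The information in the fine scales}

Let $(Z_r)_{r>0}$ be a Cauchy process independent of $\omega$, so that the increments are independent and $Z_r$ has density $P_r$. Put
\[
 \xi[t]=\xi+Z_{e^{-t}}.
\]
For $s<t$ the variables $\omega$, $\xi$, $\xi[t]$, $\xi[s]$ form a Markov chain. So if $\zeta$ is a finite-valued function of $\omega$, then $I(\zeta;\xi[t]\mid\xi[s])=I(\zeta;\xi[t])-I(\zeta;\xi[s])$. Let $\mu_\zeta$ be the law of $\xi$ given $\zeta$. Averaging Lemma~\ref{lem:KL} over $\zeta$ and summing over the levels, we get
\begin{equation}\label{eq:info}
 \sum_{t\le s<t'}\E\,\rho(F_{\mu_\zeta}(\xi,e^{-s}),F_\mu(\xi,e^{-s}))^2\le4I(\zeta;\xi[t'+1]\mid\xi[t]).
\end{equation}
We have $I(\xi;\xi[t]\mid\DD_t(\xi))=O(1)$ by \eqref{eq:harnack}, and $H(\DD_t(\xi)\mid\xi[t])=O(1)$ since $\E\log(1+|Z_1|)<\infty$. Consequently
\begin{equation}\label{eq:grid}
 I(\zeta;\xi[t])=H_t-H(\DD_t(\xi)\mid\zeta)+O(1).
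\end{equation}
For an integer $t\ge0$, let $\vvv_t$ be the shortest prefix of $\omega$ with $r_{\vvv_t}\le e^{-t}$.

\begin{lemma}\label{lem:budget}
As $n\to\infty$,
\[
 \sup_{t\ge\chi n}I(\omega|_n;\xi\mid\xi[t])=o(n)\qquad\text{and}\qquad\sup_{t\ge0}I(\vvv_t;\xi[t+n]\mid\xi[t])=o(n).
\]
\end{lemma}

\begin{proof}
By the ergodic theorem, $k_{\omega|_n}/n\to\chi$ in $L^1$. Hence $H(\DD_{\chi n}(\xi)\mid\omega|_n)=o(n)$, and the first claim follows from \eqref{eq:grid} and \eqref{eq:FH}.

For $s\ge t$, bounded distortion and \eqref{eq:grid} give $I(\vvv_t;\xi[s])=H_s-H_{s-t}+O(1)$. Using this also with $n$ in place of $t$, we obtain
\begin{align*}
 I(\vvv_t;\xi[t+n]\mid\xi[t])&=H_{t+n}-H_n-H_t+O(1)\\
 &=I(\vvv_n;\xi[t+n])-H_n+O(1)\le I(\vvv_n;\xi)-\alpha n+o(n).
\end{align*}
Let $\eps>0$ and $n'=\lceil(1+\eps)n/\chi\rceil$. The word $\vvv_n$ has length $O(n)$ and is a prefix of $\omega|_{n'}$ with probability $1-o(1)$. Thus
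\[
 I(\vvv_n;\xi)\le I(\omega|_{n'};\xi)+H(\vvv_n\mid\omega|_{n'})\le(1+\eps)\alpha n+o(n).\qedhere
\]
\end{proof}

\subsection{Aperiodicity}

The next proposition plays the role of the non-saturation statements in \cite{H15,FR,OAI}. It is important that it holds at every deep level and not only on average.

\begin{proposition}\label{prop:aper}
Suppose that $\alpha<d$. For every $\eps>0$ there is $\eta>0$ such that, for all sufficiently large $t$, the scenery $F_\mu(\xi,e^{-t})$ is $\eta$-aperiodic with probability at least $1-\eps$.
\end{proposition}

\begin{proof}
For $w\in\R^d$ put $J_w(F)=\|\partial_w\log F\|_{L^2(m)}$. This is a seminorm in $w$, it is continuous in $F$, and it vanishes exactly when $F$ is constant in the direction $w$. By compactness, if $B$ ranges over a compact set of linear similarities and $w$ over a bounded set, then $J_{B^{-1}w}(F\circ B)$ is uniformly small when $J_w(F)$ is small.

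Let $F$ be periodic, so that $F(x+w,r)=aF(x,r)$ for a constant $a$. Letting $r\to\infty$ in \eqref{eq:harnack} shows that $a=1$. Then $\partial_w\log F$ vanishes somewhere on each segment $[x,x+w]\times\{r\}$, and \eqref{eq:harnack} gives $|\partial_w\log F(x,r)|\le C/r^2$. Therefore $J_w(F\circ A)\le Ce^{-n}$ for every homothety $A$ of ratio at least $e^n$.

Suppose that the proposition fails for some $\eps$, and let $n$ be large. We can then choose $t\ge0$ so that $F_\mu(\xi,e^{-t-2n})$ is as close as we please to a periodic scenery, with probability at least $\eps$. The sceneries at the levels $t\le s<t+n$ and at points within $Ce^{-t}$ of $\xi$ are obtained from this one by homotheties of ratio at least $e^n$, taken from a compact set depending only on $n$. Hence, with probability at least $\eps$, the word $\vvv=\vvv_t$ admits a unit vector $w$ such that
\[
 J_w(F_\mu(x,e^{-s}))\le Ce^{-n}\qquad\text{for all $x\in\fii_\vvv(X)$ and $t\le s<t+n$.}
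\]
By \eqref{eq:info} and Lemma~\ref{lem:budget}, one of these words also satisfies
\[
 \sum_{t\le s<t+n}\int\rho(F_{\fii_\vvv\mu}(x,e^{-s}),F_\mu(x,e^{-s}))^2\,d(\fii_\vvv\mu)(x)=o(n).
\]
Pass to a sequence of $n$ along which $\hat\fii_\vvv$ converges to a conformal map $f$ and $w$ converges to a unit vector $w_0$. Call a continuous vector field $V$ on $X$ \emph{flat} if
\[
 \frac1n\sum_{0\le s<n}\int J_{V(x)}(F_\mu(x,e^{-s}))\,d\mu(x)\to0
\]
along this sequence. The two preceding estimates and Lemma~\ref{lem:change} show that $(Df)^{-1}w_0$ is flat.

If $V$ is flat, then so is $(D\fii_i)^{-1}(V\circ\fii_i)$. Indeed, since $\fii_i\mu\le\mu/p_i$, we may integrate against $\fii_i\mu$ in the definition of flatness. We may then replace $F_\mu$ by $F_{\fii_i\mu}$, by Lemma~\ref{lem:KL} with $K\le\log(1/p_i)$, and finally apply Lemma~\ref{lem:change}. Thus all the fields $D(f\circ\fii_\uuu)^{-1}w_0$ are flat. By Lemma~\ref{lem:span} and compactness, finitely many of them span $\R^d$ at every point of $X$. It follows that the constant fields are flat.

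A scenery which is constant in all directions of $\R^d$ has the form $a+br$ with $a,b\ge0$, and so satisfies $F(0,e^{-1})\le F(0,1)$. Averaging the continuous function $F\mapsto\log(F(0,e^{-1})/F(0,1))$ over the levels $0\le s<n$, we get
\[
 \int\log U_\mu(x,e^{-n})\,d\mu(x)\le o(n)
\]
along our sequence. But $U_\mu(x,e^{-n})\ge ce^{dn}\mu(\DD_n(x))$, so the integral is at least $dn-H_n-O(1)=(d-\alpha)n+o(n)$. This contradicts $\alpha<d$.
\end{proof}

\subsection{Entropy at exponential scales}

The following estimate is a pointwise version of \cite[Theorem~1.4]{H14}. Related estimates underlie \cite{H15,HS,R,FR}, where they are obtained from inverse theorems for entropy.

\begin{proposition}\label{prop:exp}
If $\alpha<d$, then for every $A\in\N$,
\[
 \int H(\DD_{An}(G_n(z)))\,d\mu(z)\le\alpha\chi n+o(n).
\]
\end{proposition}

\begin{proof}
Put $L=An$ and $L'=L+\lceil\chi n\rceil$. The left-hand side equals $H(\DD_L(\xi)\mid\xi_n)$, so up to $O(1)$ it is at most
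\[
 H(\DD_{L'}(\xi)\mid\DD_L(\xi_n))=H(\DD_L(\xi_n)\mid\DD_{L'}(\xi))+H_{L'}-H_L.
\]
By \eqref{eq:FH}, it suffices to show that $H(\DD_L(\xi_n)\mid\DD_{L'}(\xi))=o(n)$.

Fix a small $\beta>0$. By Proposition~\ref{prop:aper}, choose $\eta$ so that at each deep level the scenery of $\mu$ at $\xi_n$ is $2\eta$-aperiodic with probability at least $1-\beta^2$. Let $\delta=\delta(\eta)$. Put $k=k_{\omega|_n}$, let $x$ be the center of $\DD_{L'}(\xi)$, and let $B$ approximate $e^kDG_n(\xi_n)$ in a finite set of linear similarities which is sufficiently fine in terms of $\delta$. The sceneries $F_s=F_\mu(x,e^{-s-k}B)$ are determined by $\DD_{L'}(\xi)$ and by the pair $(k,B)$, which has entropy $O(\log n)$.

Consider the levels $\beta L\le s\le(1-\beta)L$. With probability $1-o(1)$ we have $|k-\chi n|\le\beta L/4$, and then $s+k\ge\lceil\chi n\rceil$ and $e^{s+k}|x-\xi|=o(1)$. By \eqref{eq:info} and Lemma~\ref{lem:budget}, with probability $1-o(1)$ the sceneries of $\mu$ and $G_n\mu$ at $\xi$ are $o(1)$-close at all but $o(n)$ levels beyond $\chi n$. Together with Lemma~\ref{lem:change}, this shows that with probability $1-o(1)$ we have $\rho(F_\mu(\xi_n,e^{-s}),F_s)\le\delta$ for all but $\beta L$ of the levels considered.

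By Markov's inequality and $\delta<\eta$, it follows that with probability at least $1-2\beta$ the point $\xi_n$ satisfies \eqref{eq:match} for all but $5\beta L$ of the levels $0<s\le L$. On this event, Lemma~\ref{lem:count} confines $\xi_n$ to $Ce^{\kappa(5\beta)L}$ cubes of mesh $e^{-L}$, determined by $(x,k,B)$. Hence
\[
 H(\DD_L(\xi_n)\mid\DD_{L'}(\xi))\le(\kappa(5\beta)+2\beta d)L+O(\log n),
\]
and $\beta$ was arbitrary.
\end{proof}

\section{Differences of compositions and the derivative cocycle}\label{sec:cocycle}

This section is where the remaining hypotheses of Theorem~\ref{thm:main} are used, and we assume them from now on. If $\Phi$ is conjugate to a self-similar system, we replace it by that system, acting on a large ball. This changes neither the dimensions, nor $h(\mathbf p)$ and $\chi$, nor irreducibility. There are then two cases, and in each we fix a window length $M=M(n)$:
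\begin{itemize}
\item[(N)] $\Phi$ is not conjugate to a self-similar system, and $M=n$;
\item[(S)] $\Phi$ is self-similar and non-elementary, so that $d\ge3$, and $M=\lceil\log^2n\rceil$.
\end{itemize}
We write $\Phi_n=\{\fii_\uuu:\uuu\in\II^n\}$. Random words have independent letters with law $\mathbf p$.

\subsection{Differences of compositions}

We call a word $\aaa$ \emph{$n$-regular} if every difference $\Delta=g-g'$ with $g,g'\in\Phi_n$ satisfies
\begin{equation}\label{eq:regular}
 |\Delta(z)-\Delta(z')|\le e^{-2n}|\Delta(z)|\qquad\text{for all }z,z'\in\fii_\aaa(\Omega).
\end{equation}
By the identity principle, the map $g\mapsto g(z)$ is then injective on $\Phi_n$ for every $z\in\fii_\aaa(\Omega)$.

\begin{lemma}\label{lem:regular}
There are $A\in\N$ and infinitely many $n$ for which a random word of length $An$ is $n$-regular with probability at least $1-e^{-n}$.
\end{lemma}

\begin{proof}
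We claim that, for infinitely many $n$, every nonzero difference $\Delta$ and every small $r>0$ satisfy
\begin{equation}\label{eq:logder}
 \|D\Delta\|\le C^nr^{-3}|\Delta|\qquad\text{on }B(z,r)
\end{equation}
for all $z\in X$ outside a set of measure $C^nr^\tau$. Granting this, take $r=e^{-A'n}$ with $A'$ so large that the at most $N^{2n}$ exceptional sets have total measure at most $e^{-n}$. If $\xi$ lies outside them and $A$ is large, then integrating \eqref{eq:logder} in the ball $B(\xi,C\lambda^{An})$ shows that $\omega|_{An}$ is $n$-regular.

Let $d\ge3$. For a M\"obius map $g$, both $Q_g=1/\|Dg\|$ and $Q_gg$ are polynomial of degree at most two. So $P=Q_gQ_{g'}\Delta$ is a polynomial map of degree at most four. By \eqref{eq:poly}, applied to its largest coordinate, we have $|P|\ge r\sup_\Omega|P|$ on $B(z,r)$ for $z$ outside a set of measure $Cr^\tau$. Since $\|DP\|\le C\sup_\Omega|P|$ and $|\nabla\log Q_g|+|\nabla\log Q_{g'}|\le C$ on $\Omega$, the claim follows.

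Let $d\le2$. The differences are holomorphic and uniformly bounded on a fixed complex domain $V\supset\ol\Omega$. Fix a compact neighborhood $V'\subset V$ of $\ol\Omega$. By Lemma~\ref{lem:zero}, it suffices to show that $\Delta$ has at most $C^n$ zeros in $V'$, and that \eqref{eq:logder} holds when the disc $B(z,2r)$ contains none of them.

Under alternative \eqref{it:des}, the function $\log(C/|\Delta|)$ is positive and superharmonic on $V$, and at most $C^n$ at some point of $\ol\Omega$. By the mean value inequality along chains of discs, its integral over any fixed compact subset of $V$ is at most $C^n$. Testing its Laplacian against a cutoff function bounds the number of zeros, and the gradient estimate for harmonic functions gives \eqref{eq:logder}.

Under alternative \eqref{it:alg}, take the polynomials $P_i$ irreducible and of degree at most $q$. Let $\mathcal K$ be the field of meromorphic functions on $V$ generated by $z$ and by the compositions along all suffixes of two words representing $g$ and $g'$. Of two consecutive compositions, each has degree at most $q$ over the field generated by the other. So $\mathcal K$ has degree at most $q^{2n}$ over $\C(g)$ and over $\C(g')$. The domain $V$ embeds in the compact Riemann surface of $\mathcal K$, on which $\Delta$ has at most $2q^{2n}$ poles. Hence $\Delta$ is either constant or takes each value at most $2q^{2n}$ times in $V$, which bounds the zeros. If $\Delta$ is nonconstant and has no zeros in $B(x,r)$, then by Bloch's theorem the image of this disc under $\log\Delta$ contains a disc of radius $cr|\Delta'(x)/\Delta(x)|$. That disc cannot contain more than $2q^{2n}$ points which are congruent modulo $2\pi i$, and \eqref{eq:logder} follows.
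\end{proof}

\begin{lemma}\label{lem:scales}
For $z\in X$ and large $n$, there are at most $e^{CM}$ integers $t$ such that $e^{-t-1}<|g(z)-g'(z)|\le e^{-t}$ for some $g,g'\in\Phi_n$.
\end{lemma}

\begin{proof}
In case (N) there are at most $N^{2n}$ pairs. In case (S), each coordinate of $g(z)-g'(z)$ is an integer combination, with coefficients at most $C^n$, of $q\le n^C$ fixed real numbers: the monomials of degree at most $n+1$ in the coefficients of the generators and the coordinates of $z$. By Cramer's rule, any $q+1$ such combinations satisfy a nontrivial integer relation with coefficients at most $R=q!C^{nq}$. So there are no $q+1$ nonzero combinations each of which is more than $(q+1)R$ times the next in modulus. The logarithms of the nonzero moduli are thus covered by $q$ intervals of length $\log((q+1)R)$, and the number of $t$ is polynomial in $n$.
\end{proof}

\subsection{Non-concentration of the derivative}

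In case (N) we use the pre-Schwarzian derivatives $T_f=\nabla\log\|Df\|$ of the maps $f\in\LL$. These are the dual projections of \cite{BKT,Ka}. There they are required to be pairwise distinct, whereas we only need that they are not all equal. This yields a version of the uniform non-integrability of Dolgopyat \cite{D98}.

In case (S) we use the Solovay--Kitaev theorem in the following form: every dense subgroup of a compact connected semisimple Lie group contains a finite set such that each element of the group is within $\eps$ of a word of length $O(\log^C(1/\eps))$ in this set; see \cite{D02,Ku}. Its conversion into a spectral estimate is well known \cite{D02,V}.

\begin{proposition}\label{prop:spread}
There is $c_1>0$ such that for all large $n$, all finite words $\uuu$, and all $w\in\R^d\setminus\{0\}$,
\[
 \int\sup_{w'\in\R^d}\PP\bigl\{|D\fii_{\uuu\bbb}(y)^{-1}w-w'|\le e^{-M}|D\fii_{\uuu\bbb}(y)^{-1}w|\bigr\}\,d\mu(y)\le e^{-c_1M},
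\]
where $\bbb$ is a random word of length $n$.
\end{proposition}

\begin{proof}[Proof in case {\rm(N)}]
Put $\Lambda_\uuu=\log\|D\fii_\uuu\|$. The Hessians of these functions are uniformly bounded, and the chain rule gives
\begin{equation}\label{eq:suffix}
 \nabla\Lambda_{\uuu\vvv}=\nabla\Lambda_\vvv+O(\lambda^{|\vvv|}).
\end{equation}
If all the $T_f$ with $f\in\LL$ were equal, then $T_{f\circ\fii_i}=T_f$, and $f$ would conjugate $\Phi$ to a self-similar system. So the fields $T_f-T_{f'}$ with $f,f'\in\LL$ are not all zero. We have
\[
 T_{f\circ\fii_i}-T_{f'\circ\fii_i}=(D\fii_i)^\top\bigl((T_f-T_{f'})\circ\fii_i\bigr),
\]
and $(D\fii_i)^\top$ is a multiple of $(D\fii_i)^{-1}$. By Lemma~\ref{lem:span}, these fields span $\R^d$ everywhere. Compactness and \eqref{eq:suffix} now give $k\in\N$ with the following property: for any two sufficiently close points $x,x'\in X$ there are $\iii,\jjj\in\II^k$ such that
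\begin{equation}\label{eq:uni}
 \bigl|(\Lambda_{\aaa\iii}(x)-\Lambda_{\aaa\iii}(x'))-(\Lambda_{\aaa'\jjj}(x)-\Lambda_{\aaa'\jjj}(x'))\bigr|\ge c|x-x'|
\end{equation}
for all finite words $\aaa$ and $\aaa'$.

Let $y,y'\in X$ with $|y-y'|\ge e^{-n/2}$, and let $J$ be an interval of length $10e^{-n}$. Reveal $\bbb$ from right to left in blocks of length $k$. Suppose that the revealed suffix $\vvv$ has length between a large constant and a small multiple of $n$. Then \eqref{eq:uni} applies to $x=\fii_\vvv(y)$ and $x'=\fii_\vvv(y')$, and its right-hand side exceeds the length of $J$. Hence one value of the next block rules out the event $\Lambda_{\uuu\bbb}(y)-\Lambda_{\uuu\bbb}(y')\in J$. This event thus has probability at most $e^{-cn}$.

For each $y$, let $E_y\subseteq\II^n$ be an event realizing the supremum in the statement. On $E_y$ the number $\Lambda_{\uuu\bbb}(y)$ lies in an interval of length $5e^{-n}$. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:zero},
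\[
 \Bigl(\int\PP(E_y)\,d\mu(y)\Bigr)^2\le\iint\PP(E_y\cap E_{y'})\,d\mu(y)\,d\mu(y')\le e^{-cn}+Ce^{-\tau n/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof in case {\rm(S)}]
Let $O_\uuu$ be the orthogonal part of $\fii_\uuu$, let $\mathsf K$ be the closed group generated by the $O_i$, and let $\mathsf S$ be the commutator subgroup of its identity component. Then $\mathsf S$ is compact, connected, semisimple, and normal in $\mathsf K$. It is nontrivial because $\Phi$ is non-elementary, so by irreducibility it fixes no nonzero vector.

The groups $\Gamma_k$ generated by the elements $O_\iii^{-1}O_\jjj$ with $\iii,\jjj\in\II^k$ increase with $k$, and their union $\Gamma$ satisfies $O_i^{-1}\Gamma O_i\subseteq\Gamma$. By compactness, $\ol\Gamma$ is normal in $\mathsf K$. The quotient is abelian, as all the $O_i$ have the same image, and hence $\mathsf S\subseteq\ol\Gamma$. Taking commutators of the elements of $\Gamma$ in the identity component of $\ol\Gamma$, we see that $\Gamma\cap\mathsf S$ is dense in $\mathsf S$. Fix $k$ such that $\Gamma_k$ contains the finite set which the Solovay--Kitaev theorem provides for $\Gamma\cap\mathsf S$.

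Let $q=\lceil e^{2M}\rceil$, and consider the operator $\mathsf Pf(x)=\sum_ip_if(O_i^{-1}x)$ on the polynomials of degree at most $q$ on the unit sphere. These polynomials satisfy $\|f\|_\infty+\|\nabla f\|_\infty\le q^C\|f\|_2$. Write $\bar f$ for the $\mathsf S$-average of $f$. The subspace $\{\bar f=0\}$ is $\mathsf K$-invariant. If a unit vector $f$ in this subspace has $\|\mathsf P^kf\|_2^2=1-\eps^2$, then the generators of $\Gamma_k$ move $f$ by $O(\eps)$. Consequently every element of $\mathsf S$ moves it by at most $\frac12+O(\eps M^C)$. Since $\bar f=0$, this forces $\eps\ge cM^{-C}$. As $M=\lceil\log^2n\rceil$, we conclude that for large $n$ every polynomial $f$ of degree at most $q$ satisfies
\[
 \|\mathsf P^n(f-\bar f)\|_\infty\le e^{-M}\|f\|_\infty.
\]

For a unit vector $v$, apply this to $f(x)=(1-|x-v|^2/4)^q$, which has degree $q$ on the sphere. It is at least $c$ on $B(v,2e^{-M})$ and at most $e^{-M}$ outside $B(v,e^{-M/2})$. Some one-parameter subgroup of $\mathsf S$ moves $v$ at a speed bounded below uniformly in $v$, so the latter ball has $ce^{M/2}$ disjoint images under $\mathsf S$. Thus $\bar f\le Ce^{-M/2}$. It follows that
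\[
 \PP\{|O_\bbb^{-1}x-v|\le2e^{-M}\}\le C\,\mathsf P^nf(x)\le Ce^{-M/2}
\]
for all unit vectors $x$ and $v$. It remains to take $x=O_\uuu^{-1}w/|w|$ and $v=w'/|w'|$.
\end{proof}

\section{The dimension formula}\label{sec:proof}

We first show that two close compositions can be told apart within a window of $O(M)$ levels, however deep this window lies. We then convert this into a lower bound on information, and finally sum over the windows.

\subsection{Almost singularity of close compositions}

\begin{proposition}\label{prop:pair}
Suppose that $\alpha<d$ and let $A\in\N$. There are $\gamma>0$ and $A_1\in\N$ such that the following holds for all large $n$. Let $\aaa\in\II^{An}$ be $n$-regular, let $z\in\fii_\aaa(X)$, let $t\ge A_1n$ be an integer, and put
\[
 f_g(\bbb,x)=U_{g\fii_{\aaa\bbb}\mu}(x,e^{-t-5M})\qquad\text{for $g\in\Phi_n$ and $\bbb\in\II^n$.}
\]
Then there are sets $E(g,\bbb)\subseteq X$ with $\mu(E(g,\bbb))\ge\frac12$ such that
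\begin{equation}\label{eq:pair}
 \sum_{\bbb\in\II^n}p_\bbb\,\mu\Bigl\{y\in E(g,\bbb):\frac{f_{g'}}{f_g}\bigl(\bbb,g(\fii_{\aaa\bbb}(y))\bigr)\ge e^{-\gamma M}\Bigr\}\le2e^{-\gamma M}
\end{equation}
whenever $g,g'\in\Phi_n$ and $e^{-t-M}\le|g(z)-g'(z)|\le e^{-t+M}$.
\end{proposition}

\begin{proof}
Choose $\beta\in(0,\frac12)$ with $6\kappa(\beta)\le c_1/2$. Let $\eta$ be given by Proposition~\ref{prop:aper} for $\eps=\beta/24$, and let $\delta=\delta(\eta)$. Given $g=\fii_\uuu$ and $\bbb$, write $\psi=\fii_{\uuu\aaa\bbb}$ and $k=k_{\uuu\aaa\bbb}$. Choose $A_1$ so large that always $t\ge2k+20n$, and consider the window of $6M$ levels
\[
 \mathcal W_k=\{s:t-k-2M<s\le t-k+4M\}.
\]
Let $E(g,\bbb)$ be the set of $y\in X$ with the following two properties:
\begin{itemize}
\item the error in Lemma~\ref{lem:change} at the point $y$ is at most $\delta/4$ at all levels $s\ge n$;
\item $F_\mu(y,e^{-s})$ is $\eta$-aperiodic for all but $\beta M$ of the levels $s\in\mathcal W_k$.
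\end{itemize}
By Markov's inequality, this set has measure at least $\frac12$ for large $n$.

Fix $g'$ as in the statement, and put $\psi'=g'\circ\fii_{\aaa\bbb}$, $w=g(z)-g'(z)$, and $r=e^{-t-5M}$. Let $Y_\bbb$ be the set appearing in \eqref{eq:pair}, and call $\bbb$ \emph{heavy} if $\mu(Y_\bbb)\ge e^{-\gamma M}$. It suffices to bound the contribution of the heavy words by $e^{-\gamma M}$.

We first show that for a heavy word the sceneries of $\psi\mu$ and $\psi'\mu$ mostly agree. Let $\nu$ be the image under $\psi$ of the normalized restriction of $\mu$ to $Y_\bbb$, so that $\nu\le e^{\gamma M}\psi\mu$. By the definition of $Y_\bbb$ and \eqref{eq:harnack},
\begin{equation}\label{eq:dom}
 U_\nu(\cdot,r)\le Ce^{2\gamma M}U_{\psi'\mu}(\cdot,r)
\end{equation}
on the $r$-neighborhood of $\psi(Y_\bbb)$. The convolution of $\nu$ with the uniform distribution on $B(0,r)$ is carried by this neighborhood and has density at most $CU_\nu(\cdot,r)$. Its density is thus bounded everywhere by the right-hand side of \eqref{eq:dom}. Convolving with $P_r$ and using \eqref{eq:harnack} again, we see that \eqref{eq:dom} holds on all of $\R^d$. Hence $P_r*\nu$ has relative entropy at most $2\gamma M+C$ with respect to both $P_r*\psi\mu$ and $P_r*\psi'\mu$. Lemma~\ref{lem:KL} and the triangle inequality give
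\begin{equation}\label{eq:agree}
 \sum_{s\in\mathcal W_k}\int\rho(F_{\psi\mu}(x,e^{-s-k}),F_{\psi'\mu}(x,e^{-s-k}))^2\,d\nu(x)\le C\gamma M+C.
\end{equation}

Next we pull this back to $\mu$. By \eqref{eq:regular} we have $|\psi-\psi'-w|\le e^{-2n}|w|$ on $\Omega$. The second derivatives of $\psi-\psi'$ are bounded, so Taylor's formula gives $\|D\psi-D\psi'\|\le C|w|^{1/2}\le e^{-2n-k}$ on $X$. For $y\in X$, the point
\[
 y'=y+D\psi'(y)^{-1}(\psi(y)-\psi'(y))
\]
therefore satisfies
\begin{equation}\label{eq:shift}
 |y'-y-D\psi(y)^{-1}w|\le Ce^{-2n}|D\psi(y)^{-1}w|,\qquad ce^{-M}\le e^{t-k}|y'-y|\le Ce^{M}.
\end{equation}
Since $t-k\ge20n\ge20M$, we have $|y'-y|\le e^{-3s/4}$ for all $s\in\mathcal W_k$. If $y\in E(g,\bbb)$, then Lemma~\ref{lem:change}, applied to $\psi$ and to $\psi'$ at the same point $y$, gives
\begin{align*}
 \rho\bigl(F_{\psi\mu}(\psi(y),e^{-s}D\psi(y)),F_\mu(y,e^{-s})\bigr)&\le\delta/4,\\
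 \rho\bigl(F_{\psi'\mu}(\psi(y),e^{-s}D\psi'(y)),F_\mu(y',e^{-s})\bigr)&\le\delta/4.
\end{align*}
The frames $e^kD\psi(y)$ and $e^kD\psi'(y)$ lie in a fixed compact set and are $e^{-2n}$-close. So if $\gamma$ is small enough in terms of $\beta$ and $\delta$, then \eqref{eq:agree} and Markov's inequality give a set $Y'_\bbb\subseteq Y_\bbb$ with $\mu(Y'_\bbb)\ge\frac12\mu(Y_\bbb)$ on which
\[
 \rho(F_\mu(y',e^{-s}),F_\mu(y,e^{-s}))\le\delta\qquad\text{for all but $\beta M$ of the levels $s\in\mathcal W_k$.}
\]

Finally we fix $y$ and let $\bbb$ range over the heavy words with $y\in Y'_\bbb$. There are $O(n)$ possible values of $k$. For each of them, apply Lemma~\ref{lem:count} on $\mathcal W_k$ with $F_s=F_\mu(y,e^{-s})$. It shows that the corresponding points $y'$ are covered by $e^{c_1M/2}$ sets of diameter $e^{-(t-k)-4M}$. By \eqref{eq:shift}, the vector $D\fii_{\uuu\aaa\bbb}(y)^{-1}w$ is then within relative distance $e^{-M}$ of one of $Cne^{c_1M/2}$ vectors which do not depend on $\bbb$. Integrating in $y$ and using Proposition~\ref{prop:spread}, we obtain
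\[
 \sum_{\bbb\text{ heavy}}p_\bbb\,\mu(Y_\bbb)\le2\sum_{\bbb\text{ heavy}}p_\bbb\,\mu(Y'_\bbb)\le Cne^{-c_1M/2}.
\]
As $M\ge\log^2n$, this is at most $e^{-\gamma M}$ if $\gamma\le c_1/4$ and $n$ is large.
\end{proof}

\subsection{From pairs to information}

The next lemma has no additive error term. This matters because the entropy in a single window may be very small.

\begin{lemma}\label{lem:decode}
For all $a,\gamma\in(0,1)$ there is $c>0$ such that the following holds for all large $M$. Let $G$ be a finite-valued random variable with law $\theta$, and let $W$ have a positive density $f_g$ given $G=g$, with respect to a fixed measure. Suppose that some pairs $(g,g')$ with $g\ne g'$ are declared \emph{far}, and that an event $\mathcal E$ satisfies
\[
 \PP(\mathcal E\mid G=g)\ge a\qquad\text{and}\qquad\PP\bigl(\mathcal E\cap\{f_{g'}(W)\ge e^{-\gamma M}f_g(W)\}\mid G=g\bigr)\le e^{-\gamma M}
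\]
for all $g$ and all far pairs $(g,g')$. If $q(g)=\theta\{g':(g,g')\text{ is not far}\}$, then
\[
 I(G;W)\ge c\,\E\min\{-\log q(G),M\}.
\]
\end{lemma}

\begin{proof}
Write $I=I(G;W)$, $f=\sum_g\theta(g)f_g$, and $L(g)=\min\{-\log q(g),M\}$. For a far pair, the set $\{f_{g'}<e^{-\gamma M}f_g\}$ has mass at least $a-e^{-\gamma M}$ under $f_g$ and at most $e^{-\gamma M}$ under $f_{g'}$. Hence $\|f_g-f_{g'}\|_1\ge a$, and Pinsker's inequality gives
\[
 I\ge\tfrac12\E\|f_G-f\|_1^2\ge\tfrac18\sum_{g,g'}\theta(g)\theta(g')\|f_g-f_{g'}\|_1^2\ge\tfrac18a^2\,\E(1-q(G)).
\]
For any fixed $q_0>0$, this bounds $\E[L(G);q(G)>q_0]$ by a multiple of $I$.

To treat the small values of $q$, put $R=f(W)/f_G(W)$. Since $\E R=1$, we have $I=\E(R-1-\log R)$. The integrand is nonnegative, and therefore
\begin{equation}\label{eq:R}
 I\ge\tfrac12\E[-\log R;\,R\le e^{-2}].
\end{equation}
Let $f^*$ be the pointwise sum of those terms $\theta(g')f_{g'}$ for which $f_{g'}>e^{\gamma M/4}f$. Then $\E[f^*(W)/f(W)]=\PP(R<e^{-\gamma M/4})\le8I/(\gamma M)$. So the event $\mathcal B=\{f^*(W)>f(W)/2\}$ has probability at most $16I/(\gamma M)$.

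Condition on $G=g$. Each ratio $f_{g'}(W)/f_g(W)$ then has mean one. By two applications of Markov's inequality, with probability at least $a-a/4-e^{-\gamma M/2}\ge a/2$ the event $\mathcal E$ occurs and
\begin{gather*}
 \sum_{(g,g')\text{ not far}}\theta(g')f_{g'}(W)\le\frac{4q(g)}af_g(W),\\
 \theta\{g':(g,g')\text{ is far and }f_{g'}(W)\ge e^{-\gamma M}f_g(W)\}\le e^{-\gamma M/2}.
\end{gather*}
If moreover $\mathcal B$ does not occur, then at the point $W$ we have
\[
 f\le(4q(g)/a+e^{-\gamma M})f_g+e^{-\gamma M/4}f+\tfrac12f,
\]
so that $R\le16q(g)/a+4e^{-\gamma M}$. If $q_0$ is small and $q(g)\le q_0$, this gives $R\le e^{-2}$ and $-\log R\ge\frac\gamma2L(g)$. By \eqref{eq:R},
\[
 I\ge\tfrac\gamma4\bigl(\tfrac a2\E[L(G);q(G)\le q_0]-M\,\PP(\mathcal B)\bigr)\ge\tfrac{a\gamma}8\E[L(G);q(G)\le q_0]-4I.\qedhere
\]
\end{proof}

\subsection{Summing over the windows}

\begin{proof}[Proof of \eqref{eq:main}]
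By the upper bound noted after \eqref{eq:FH}, we may assume that $\alpha<d$, and we have to show that $h(\mathbf p)\le\alpha\chi$. Take $A$ and a large $n$ from Lemma~\ref{lem:regular}. Fix an integer $B>d+C$, where $C$ is the constant of Lemma~\ref{lem:scales}. Enlarge the constant $A_1$ of Proposition~\ref{prop:pair} so that $t_0=A_1n$ satisfies $t_0-BM\ge\chi n'$, where $n'=(A+2)n$. Split $\omega|_{n'}$ into words of lengths $n$, $An$, and $n$, so that
\[
 \xi=G(\fii_{\aaa\bbb}(\xi_{n'})),\qquad G=G_n.
\]
The variables $G$, $\aaa$, $\bbb$, and $\xi_{n'}$ are independent.

Condition for now on an $n$-regular value of $\aaa$, and write $I_\aaa$ for mutual information under this conditioning. Choose $z\in\fii_\aaa(X)$ minimizing $H(\DD_{t_0}(G(z)))$, and call the minimum $H_\aaa$. Let $\vartheta$ be the law of $T=G(z)$. For $t\in\{t_0,t_0+M,t_0+2M,\ldots\}$ put
\[
 \Gamma_t=\log\frac{\vartheta(B(T,e^{-t}))}{\vartheta(B(T,e^{-t-M}))}.
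\]
Since $T$ determines $G$, telescoping gives
\begin{equation}\label{eq:telescope}
 H(G)\le H_\aaa+O(1)+\sum_t\E\Gamma_t.
\end{equation}
By covering $\R^d$ with cubes of diameter $e^{-t-M}$, we see that $\E e^{\Gamma_t}\le Ce^{dM}$. Hence
\begin{equation}\label{eq:trunc}
 \E\Gamma_t\le B\,\E\min\{\Gamma_t,M\}+Ce^{(d-B)M}.
\end{equation}

Fix $t$. Translate the grid of mesh $4de^{-t}$ by an independent uniform vector, and let $Q$ be the cube containing $T$. Given $T$, this cube contains $B(T,e^{-t})$ with probability at least $\frac12$. Conditionally on $Q$, we apply Lemma~\ref{lem:decode} to $G$ and $W=(\bbb,\xi[t+5M])$, declaring $(g,g')$ far if $|g(z)-g'(z)|>e^{-t-M}$. The conditional densities of $W$ are the functions $f_g$ of Proposition~\ref{prop:pair}. Let $\mathcal E$ be the event that $\xi_{n'}\in E(G,\bbb)$ and $|\xi[t+5M]-\xi|\le e^{-t-5M}$. The diameter of $Q$ is at most $e^{-t+M}$, so \eqref{eq:pair} and \eqref{eq:harnack} verify the hypotheses of the lemma, with $\gamma/2$ in place of $\gamma$ and with $a$ depending only on $d$. If $B(T,e^{-t})\subseteq Q$, then $-\log q(G)\ge\Gamma_t$. We conclude that
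\begin{equation}\label{eq:lower}
 \E\min\{\Gamma_t,M\}\le C\,I_\aaa(G;\xi[t+5M]\mid\bbb,Q).
\end{equation}

By the chain rule, the information on the right equals
\[
 I_\aaa(G;\xi[t-BM]\mid\bbb,Q)+I_\aaa(G;\xi[t+5M]\mid\xi[t-BM],\bbb,Q).
\]
The first term can only increase if we also condition on the independent variable $\xi_{n'}$. By \eqref{eq:regular}, the possible values of $\xi$ are then within $2e^{-t+M}$ of each other, so this term is at most $Ce^{(1-B)M}$ by \eqref{eq:harnack}. The second term can only increase if we drop $Q$, since $Q$ is a function of $G$ and of independent randomness. Put $K(s)=I_\aaa(G;\xi[s]\mid\bbb)$, which is nondecreasing in $s$. Then \eqref{eq:trunc} and \eqref{eq:lower} give
\[
 \E\Gamma_t\le C\bigl(K(t+5M)-K(t-BM)\bigr)+Ce^{(d-B)M}.
\]
We sum this over those $t$ for which $\Gamma_t$ is not identically zero. By Lemma~\ref{lem:scales} and the choice of $B$, the last terms add up to $O(1)$. The intervals $[t-BM,t+5M)$ cover each level at most $B+5$ times. So \eqref{eq:telescope} yields
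\[
 H(G)\le H_\aaa+C\,I_\aaa(G;\xi\mid\xi[t_0-BM],\bbb)+O(1).
\]

Now average over the $n$-regular words $\aaa$. The first two terms on the right are defined and nonnegative for every $\aaa$, so we may include the other words in their averages. The average of $H_\aaa$ is at most $\alpha\chi n+o(n)$ by Proposition~\ref{prop:exp}. By the chain rule and Lemma~\ref{lem:budget}, the average of the information term is
\[
 I(G;\xi\mid\xi[t_0-BM],\aaa,\bbb)\le I(\omega|_{n'};\xi\mid\xi[t_0-BM])=o(n).
\]
Hence $(1-e^{-n})H(G_n)\le\alpha\chi n+o(n)$ for infinitely many $n$, and $h(\mathbf p)\le\alpha\chi$.
\end{proof}

\subsection{The dimension of the attractor}

\begin{proof}[End of the proof of Theorem~\ref{thm:main}]
Suppose that there are no exact overlaps. Then $h(\mathbf p)=H(\mathbf p)$, and it remains to compute $\dimh(X)$. We claim that the iterate $\Phi^l=(\fii_\uuu)_{\uuu\in\II^l}$ satisfies the hypotheses of the theorem for every large prime $l$.

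Compositions of algebraic functions are algebraic. Alternative \eqref{it:des} passes from the length $n$ to the length $l\lfloor n/l\rfloor$ by adding a common prefix to the two words. The attractor does not change, so only the conjugacies to self-similar systems have to be examined. In case (N), suppose that $f$ conjugates $\Phi^l$ to a self-similar system. Then $T_f=T_{f\circ\fii_\uuu}=\nabla\Lambda_\uuu+O(\lambda^{|\uuu|})$ whenever $|\uuu|$ is a positive multiple of $l$. By \eqref{eq:suffix}, all members of $\LL$ have the same pre-Schwarzian, which we saw to be impossible. In case (S), the closed group generated by $O_i^l$ is an open subgroup, of index dividing $l$, of the closed group generated by $O_i$. The latter has finitely many components, so the two are equal for a large prime $l$. Thus $\Phi^l$ has the same group $\mathsf K$ as $\Phi$, and the claim follows.

Let $s=\dimconf(\Phi)$, and give $\uuu\in\II^l$ a weight $q_\uuu$ proportional to $r_\uuu^s$. By bounded distortion, $H(\mathbf q)=s\chi(\mathbf q)+o(l)$ and $\chi(\mathbf q)\ge cl$. Applying \eqref{eq:main} to $\Phi^l$ and letting $l\to\infty$, we get $\dimh(X)\ge\min\{d,s\}$. The reverse inequality follows by covering $X$ with cylinders.
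\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:line}]
The system is irreducible. If it is not elementary, then Theorem~\ref{thm:main} applies. Otherwise it is conjugate to a self-similar system, and so are its iterates. Then \eqref{eq:main} follows from \eqref{eq:line}, and the formula for $X$ follows as in the preceding proof.
\end{proof}

\begin{example}
On $\Omega=(0,1)$ consider the maps $x\mapsto1/(a+x)$ with $a\in\{2,2+t,3\}$, where $t>0$. The attractor consists of the continued fractions with these three digits. An exact overlap amounts to polynomial equations in $t$ with integer coefficients. These equations are nontrivial, because there are no exact overlaps for $t=2$. Hence \eqref{eq:conj} holds for every transcendental $t$, however well it is approximated by parameters with exact overlaps.
\end{example}

\begin{question}\label{q}
Does Theorem~\ref{thm:main} hold for $d\le2$ without \eqref{it:alg} or \eqref{it:des}? These alternatives enter only through Lemma~\ref{lem:regular}. Without them we cannot guarantee $n$-regular words of length $O(n)$, and for longer words Lemma~\ref{lem:budget} no longer gives an error of size $o(n)$.
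\end{question}

\section{Genericity in the plane}\label{sec:generic}

In this section $d=2$, and the systems need not be injective or irreducible. A system satisfies the \emph{strong exponential separation condition modulo M\"obius maps} if there is $c>0$ such that $\sup_{\ol\Omega}|\fii_\uuu-\psi\circ\fii_\vvv|\ge c^n$ for all $n$, all distinct $\uuu,\vvv\in\II^n$, and all M\"obius maps $\psi$.

Let $S_f=(f''/f')'-\frac12(f''/f')^2$ be the Schwarzian derivative. For a finite or infinite word $\iii=i_1i_2\cdots$, put $f_k=\fii_{i_k}\circ\cdots\circ\fii_{i_1}$, with $f_0$ the identity, and
\begin{equation}\label{eq:S}
 S_\iii=\sum_{k\ge1}(S_{\fii_{i_k}}\circ f_{k-1})(f_{k-1}')^2.
\end{equation}
Let $\mathcal G_S\subseteq\mathcal S$ consist of the systems for which $\sup_{\ol\Omega}|S_\iii-S_\jjj|$ is bounded away from zero over all pairs of words of equal length with $i_1\ne j_1$. For arbitrary $\Omega$ and $\Omega'$, K\"aenm\"aki proved that $\mathcal G_S$ is open and that its members satisfy the separation condition above; see \cite[Theorem~1.1 and Sections~8 and~10.1]{Ka}.

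His proof of density uses perturbations which peak at the boundary, and he shows that his parametrization meets period obstructions on an annulus. We also use peaks, but we introduce them by post-composing with an entire map, so that no periods arise.

\begin{proposition}\label{prop:dense}
For all $\Omega$ and $\Omega'$, the set $\mathcal G_S$ is dense in $\mathcal S$, and $\mathcal G_S\cap\mathcal S'$ is dense in $\mathcal S'$.
\end{proposition}

\begin{proof}
Let $\Phi\in\mathcal S$ and $\eps>0$. Let $R_i$ be the maximum of $|\fii_i|$ on $\ol\Omega$, attained at a point $x_i$. Choose $\eps_i\in(0,\eps)$ so that $\eps_j/R_j\le\frac12\eps_i|\fii_i'(x_i)|^2/R_i$ whenever $i<j$. For a large integer $q$ define
\[
 g_i(z)=\int_0^z\exp\Bigl(\frac{\eps_iR_i}q\Bigl(\frac w{R_i}\Bigr)^q\Bigr)\,dw\qquad\text{and}\qquad\psi_i=g_i\circ\fii_i.
\]
The map $g_i$ is entire and has no critical points, so $\psi_i$ is conformal on $\Omega'$. We have $g_i''/g_i'=\eps_i(z/R_i)^{q-1}$. As $q\to\infty$, the map $g_i$ tends to the identity in $\mathcal C^1$ on the disc $\{|z|\le R_i\}$, and in particular it becomes injective there. So for large $q$ the system $\Psi=(\psi_i)_{i\in\II}$ belongs to $\mathcal S$, is within $2\eps$ of $\Phi$, and belongs to $\mathcal S'$ if $\Phi$ does. Moreover, its contraction ratios stay away from one, and the sets $\psi_i(\ol\Omega)$ lie in a compact set $K\subset\Omega$ independent of $q$.

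The chain rule for the Schwarzian gives
\[
 S_{\psi_i}=\frac{q\eps_i}{R_i}\Bigl(\frac{\fii_i}{R_i}\Bigr)^{q-2}(\fii_i')^2+O(1)
\]
on $\ol\Omega$, uniformly in $q$. By the maximum principle, $\max_K|\fii_i|<R_i$, so $S_{\psi_i}=O(1)$ on $K$. In the series \eqref{eq:S} for $\Psi$, every Schwarzian except the first is evaluated in $K$. Hence $S_\iii=S_{\psi_{i_1}}+O(1)$ on $\ol\Omega$, uniformly in $\iii$ and $q$. If $i=i_1<j_1$, it follows that
\[
 |S_\iii(x_i)-S_\jjj(x_i)|\ge\frac{q\eps_i|\fii_i'(x_i)|^2}{2R_i}-O(1).
\]
Thus $\Psi\in\mathcal G_S$ for large $q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
The first claim follows from Proposition~\ref{prop:dense} and the results of \cite{Ka} quoted above.

For the second claim we argue as in \cite[Section~12]{Ka}. Consider the systems in $\mathcal G_S\cap\mathcal S'$ for which the fixed point $y$ of $\fii_2$ satisfies $\fii_1(y)\ne y$ and $\fii_2'(y)\notin\R$. They form an open subset of $\mathcal S'$. It is dense, since we may post-compose $\fii_1$ with a small translation and $\fii_2$ with a small rotation about $y$.

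Such a system is irreducible. Indeed, $y$ is an accumulation point of $X$, so either kind of reducibility would make $\fii_2'(y)$ real. It is not elementary, since a conjugacy $f$ to a self-similar system would give $S_\iii=S_f$ for every infinite word $\iii$. Being exponentially separated, it has no exact overlaps and satisfies alternative \eqref{it:des}. Theorem~\ref{thm:main} now gives \eqref{eq:conj}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba} S.~Baker, \emph{Iterated function systems with super-exponentially close cylinders}, Adv. Math. \textbf{379} (2021).

\bibitem{BK} B.~B\'ar\'any and A.~K\"aenm\"aki, \emph{Super-exponential condensation without exact overlaps}, Adv. Math. \textbf{379} (2021).

\bibitem{BKT} B.~B\'ar\'any, I.~Kolossv\'ary, and S.~Troscheit, \emph{On exponential separation of analytic self-conformal sets on the real line}, arXiv:2509.07888.

\bibitem{D98} D.~Dolgopyat, \emph{On decay of correlations in Anosov flows}, Ann. of Math. \textbf{147} (1998), 357--390.

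\bibitem{D02} D.~Dolgopyat, \emph{On mixing properties of compact group extensions of hyperbolic systems}, Israel J. Math. \textbf{130} (2002), 157--205.

\bibitem{FH} D.-J.~Feng and H.~Hu, \emph{Dimension theory of iterated function systems}, Comm. Pure Appl. Math. \textbf{62} (2009), 1435--1500.

\bibitem{FR} Z.~Feng and A.~Rapaport, \emph{Dimension of self-conformal measures associated to an exponentially separated holomorphic IFS}, arXiv:2608.17137.

\bibitem{Fu} H.~Furstenberg, \emph{Ergodic fractal measures and dimension conservation}, Ergodic Theory Dynam. Systems \textbf{28} (2008), 405--422.

\bibitem{H12} M.~Hochman, \emph{Geometric rigidity of $\times m$ invariant measures}, J. Eur. Math. Soc. \textbf{14} (2012), 1539--1563.

\bibitem{H14} M.~Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy}, Ann. of Math. \textbf{180} (2014), 773--822.

\bibitem{H15} M.~Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy in $\R^d$}, arXiv:1503.09043.

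\bibitem{HS} M.~Hochman and B.~Solomyak, \emph{On the dimension of Furstenberg measure for $SL_2(\R)$ random matrix products}, Invent. Math. \textbf{210} (2017), 815--875.

\bibitem{Ka} A.~K\"aenm\"aki, \emph{Exponential separation of self-conformal systems}, arXiv:2609.23743.

\bibitem{KK} S.~Kittle and C.~Kogler, \emph{The exact overlaps conjecture for self-similar measures on the real line}, arXiv:2610.10511.

\bibitem{Ku} G.~Kuperberg, \emph{How hard is it to approximate the Jones polynomial?}, Theory Comput. \textbf{11} (2015), 183--219.

\bibitem{OAI} OpenAI, \emph{The entropy-rate dimension formula for self-similar measures on the line}, preprint (2026), \texttt{github.com/openai/math}, result 148.

\bibitem{R} A.~Rapaport, \emph{Dimension of self-conformal measures associated to an exponentially separated analytic IFS on $\R$}, arXiv:2412.16753.

\bibitem{R2} A.~Rapaport, \emph{The exact overlaps conjecture for diagonal self-affine sets}, arXiv:2612.02048.

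\bibitem{V} P.~P.~Varj\'u, \emph{Random walks in compact groups}, Doc. Math. \textbf{18} (2013), 1137--1175.

\end{thebibliography}

\end{document}
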